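\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\bew}{\noindent\underline{Proof.}\ }
\newcommand{\eb}{\phantom{zzz}\hfill{$\square$}\smallskip}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Ad}{{\mathbb{A}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cA}{{\mathcal{A}}}
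\newcommand{\cD}{{\mathcal{D}}}
\newcommand{\cO}{{\mathcal{O}}}
\newcommand{\cS}{{\mathcal{S}}}
\newcommand{\cW}{{\mathcal{W}}}
\newcommand{\fM}{{\mathfrak{M}}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\Large {\bf Dense even unimodular lattices with a Frobenius group of automorphisms.}}
\vspace{1.5\baselineskip}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\sc Abstract.}
{\small For infinitely many $n$ we prove the existence of an even unimodular lattice of dimension $n$ with packing density at least $c\,n^{3/2}(\log n)^{-1}2^{-n}$. The theorem of Conway and Thompson gives $c\,2^{-n}$. The lattices are invariant under a Frobenius group whose order is about $n/\log n$. This group is made to act trivially on a discriminant group of rank $\sqrt n$, so that the gain from the automorphisms and the gain from the choice of a unimodular overlattice multiply.}

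\section{Introduction}

How large can the minimum $\min(L)=\min\{(x,x)\mid 0\neq x\in L\}$ of an even unimodular lattice $L$ of dimension $n$ be? The upper bound $2\lfloor n/24\rfloor+2$ is attained by the extremal lattices. These exist in all dimensions $n\leq 88$ divisible by $8$ (see \cite{Sak}) and in no dimension $n>163264$ (\cite{JR}). For large $n$ the classical existence result is the theorem of Conway and Thompson (\cite[Chapter II, \S 9]{MH}). It is deduced from Siegel's mass formula and provides even unimodular lattices with
$$\min(L)\geq \frac{n+\log n}{2\pi e}-C ,$$
or equivalently with packing density at least $c\,2^{-n}$. I know of no published improvement of this density by an unbounded factor.

For arbitrary real lattices more is known. Rogers \cite{Rog} gained a factor $n$ and Klartag \cite{Kla} a factor $n^2$. Both proofs deform the quadratic form continuously, which destroys integrality. A method that does respect integrality is to prescribe a group of automorphisms and to count orbits of short vectors (\cite{GZ}, \cite{Van}, \cite{Ven}, \cite{Gar}). With roots of unity Venkatesh \cite{Ven} obtained the factor $n\log\log n$ for real lattices. In \cite{AGZ} and \cite{GGS} cyclic groups are combined with Klartag's deformation.

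The starting point of this paper is Nebe's study \cite{Nebe} of automorphisms of extremal lattices of dimension 48. There, bounds on the Hermite constant show that an automorphism $\neq 1$ of a dense unimodular lattice either has no fixed vectors or has a fixed lattice of large determinant. We go in the opposite direction. We prescribe a non-abelian group $G$ all of whose fixed lattices are zero or have the largest possible determinant, and use it to produce dense lattices.

Section \ref{family} constructs an even $G$-lattice $M$ for which $M^{\#}/M$ is a trivial $G$-module of dimension $\sqrt n$ over $\F_p$. So all unimodular overlattices of $M$ are $G$-invariant, although $\Q M$ has rank only about $\log n$ over the algebra generated by $G$. This algebra is not a division algebra, and many vectors generate a module of less than the expected rank. Section \ref{dets} proves a gap in Hadamard's inequality. In Section \ref{mean} it is combined with the Siegel--Weil formula to show that such vectors are almost never short. In Section \ref{overlattice} we show that a suitable overlattice has no short vectors at all, even if the average overlattice has $c\sqrt n$ orbits of them. The total gain is of order $|G|\sqrt n$.

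The counting of orbits is taken from the papers quoted above. Degenerate vectors also have to be controlled in \cite{GGS}, where the algebra is a product of cyclotomic fields. The inclusion-exclusion in Section \ref{overlattice} adapts an idea of Schmidt \cite{Sch}. The result is asymptotic and does not produce new extremal lattices.

\begin{theorem}\label{main}
There are constants $\kappa,c,C>0$ with the following property. Let $p$ be a sufficiently large prime such that
\begin{equation}\label{param}
p-1=k\nu \quad\mbox{with } k \mbox{ odd},\quad 4\mid \nu,\quad \kappa\log p\leq \nu\leq 2\kappa\log p .
\end{equation}
Then there is an even unimodular lattice $L$ of dimension $n=(p-1)^2$ such that
\begin{itemize}
\item the packing density of $L$ is at least $\displaystyle c\,\frac{n^{3/2}}{\log n}\,2^{-n}$,
\item $\displaystyle \min(L)\geq \frac{n+4\log n-2\log\log n}{2\pi e}-C$,
\item $\Aut(L)$ contains the Frobenius group $C_p:C_k$.
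\end{itemize}
For all large $x$ the interval $[x,2x]$ contains such a prime $p$.
\end{theorem}

\section{A family of even unimodular lattices.}\label{family}

This section fixes the notation and constructs the lattice $M$. Throughout, $p,k,\nu$ satisfy (\ref{param}), and
$$n=(p-1)^2,\qquad g:=pk,\qquad \tau:=(p-1)/2 .$$
In Sections \ref{family} to \ref{overlattice} the letters $c,C$ denote positive absolute constants that do not depend on $\kappa$. The constant $\kappa$ is chosen large in terms of them, and then $p$ tends to infinity. The norm of a vector $x$ is $|x|^2=(x,x)$, the dual of a lattice $X$ is $X^{\#}$, and $\det(X)=\covol(X)^2$.

Let $G=P:\Gamma$, where $P=\langle\zeta\rangle$ has order $p$ and $\Gamma\leq\Aut(P)$ has order $k$. So $|G|=g$ is odd. Every subgroup of $G$ that does not contain $P$ is conjugate to a subgroup of $\Gamma$, hence there are at most $g$ such subgroups. A {\em $G$-lattice} is a lattice in a Euclidean space on which $G$ acts by isometries. Its inner products need not be rational.

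Give $\Q G$ the inner product for which $G$ is an orthonormal basis and put
$$\eps:=1-\frac1p\sum_{\gamma\in P}\gamma,\qquad A:=\eps\Q G,\qquad \cO:=\eps\Z G,\qquad \hat\Gamma:=\sum_{\gamma\in\Gamma}\gamma .$$
The $A$-modules are the $\Q G$-modules without non-zero $P$-fixed vectors. The unique simple one is the $p$-th cyclotomic field $K$, on which $P$ acts by multiplication and $\Gamma$ by Galois automorphisms. It has dimension $p-1$ and is free over $\Q\Gamma$. We have $A=\End_F(K)\cong F^{k\times k}$ and $A\hat\Gamma\cong K$, where $F=K^{\Gamma}$ is a CM-field of degree $\nu$. The ring of integers $\Z_F$ lies in the centre of $\cO$, so it acts on all $G$-invariant lattices in $A$-modules. Put $\eta:=1-\zeta$ and let $\varpi:=N_{K/F}(\eta)$. Then $\varpi$ generates the unique prime ideal of $\Z_F$ over $p$, and this ideal has index $p$.

The lattice $\Lambda_0:=\cO^{\#}=\Z G\cap A=\eta\cO$ is the orthogonal sum of $k$ root lattices $A_{p-1}$. So
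$$\Lambda:=\Lambda_0^{\nu}\ \subseteq\ V:=A^{\nu}$$
is an even $G$-lattice of dimension $n$ whose determinant is a power of $p$.

\begin{prop}\label{M}
There is an even $G$-invariant lattice $M$ in $V$ such that
\begin{itemize}
\item[(a)] $\varpi\Lambda\subseteq M\subseteq M^{\#}\subseteq\varpi^{-1}\Lambda$.
\item[(b)] $\cD:=M^{\#}/M$ with the form $p(x,y)\bmod p$ is a hyperbolic space of dimension $2\tau$ over $\F_p$, and $G$ acts trivially on $\cD$.
\item[(c)] If $H\leq G$ has order $h$ prime to $p$, then the fixed lattice $M^H$ has dimension $n/h$, determinant $h^{n/h}p^{2\tau}$, and $(M^{\#})^H/M^H=\cD$.
\end{itemize}
\end{prop}

\bew
Let $\fM:=\End_{\Z_F}(\Z_K)\supseteq\cO$. It is spanned by the maps $x\mapsto a\tr_{K/F}(bx)$ with $a\in\Z_K$ and $b$ in the inverse different $\eta^{1-k}\Z_K$. Hence $\fM\subseteq\eta^{1-k}\cO=\varpi^{-1}\Lambda_0$. This gives
$$\Lambda_0\subseteq\eta\fM\subseteq\fM\subseteq\varpi^{-1}\Lambda_0\quad\mbox{and}\quad \varpi\cO\subseteq\fM^{\#}\subseteq(\eta\fM)^{\#}\subseteq\cO ,$$
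so all these lattices lie between $\varpi\Lambda_0$ and $\varpi^{-1}\Lambda_0$. The left module $\fM/\eta\fM\cong(\Z_K/\eta\Z_K)^k=\F_p^k$ is trivial.

Since $4\mid\nu$, the standard lattice $\Z_p^{\nu}$ is the direct sum of two totally isotropic sublattices $E^+$ and $E^-$. Let $M$ agree with $\Lambda$ at all primes $\ell\neq p$ and put
$$M_p:=(\eta\fM\otimes E^+)\oplus(\fM^{\#}\otimes E^-),\quad\mbox{so that}\quad M_p^{\#}=(\fM\otimes E^+)\oplus((\eta\fM)^{\#}\otimes E^-).$$
Then $M$ is even and (a) holds. The group $\cD$ is the sum of two totally isotropic trivial modules of dimension $k\nu/2=\tau$, which proves (b).

We have $\dim V^H=n/h$, because $V$ is free over $\Q H$. For $\ell\neq p$ the lattice $M_\ell$ is a $G$-invariant orthogonal summand of $(\Z_\ell G)^{\nu}$. So $M_\ell^H$ is a unimodular lattice with its form multiplied by $h$. At $p$ the average over $H$ is integral. So $M_p^H$ is an orthogonal summand of $M_p$ with discriminant group $\cD^H=\cD$.
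\eb

For every maximal totally isotropic subspace $\cW\leq\cD$ the preimage of $\cW$ in $M^{\#}$ is an even unimodular lattice on which $G$ acts faithfully.

\section{Determinants of $G$-lattices.}\label{dets}

\subsection{A gap in Hadamard's inequality}

Let $X$ be a lattice generated by vectors of norm $\leq 1$. By Hadamard's inequality
$$\Delta(X):=-\log\det(X)\geq 0 .$$
The same applies to the projection of $X$ along any sublattice. Moreover every non-zero vector of $X^{\#}$ has a non-zero integral inner product with some generator. Therefore
\begin{equation}\label{had}
\det(X_1)\geq e^{-\Delta(X)}\mbox{ for all sublattices }X_1\leq X,\qquad \min(X^{\#})\geq 1 .
\end{equation}
The next lemma says that redundant generators force $\Delta(X)$ to be large.

\begin{lemma}\label{gap}
Let $X$ be a $G$-lattice of dimension $R$ with $\min(X)\geq 4/5$. Assume that $X$ is generated by $m\leq4$ distinct $G$-orbits that together consist of $N$ non-zero vectors of norm $\leq1$, no two of which are opposite. If $m>1$, assume also that each orbit spans a space whose dimension is at least half the length of the orbit. Then
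$$\Delta(X)\geq\min(R,N-R)/420 .$$
\end{lemma}

\bew
Write $\Delta=\Delta(X)$. Let the $i$-th orbit have length $N_i$ and generate a lattice $X_i$ of dimension $R_i$. Put $\beta_i:=N_i/R_i$ and $\beta:=\max\beta_i$.
\\
{\bf (A)} We first show that all orthonormal systems $u_1,\ldots,u_l$ satisfy
\begin{equation}\label{frame}
\sum_{j=1}^l\sum_v(v,u_j)^2\leq 8\beta(l+\Delta),
\end{equation}
where $v$ runs through the $N$ generators. Let $\Theta_i$ be the operator $x\mapsto\sum(x,v)v$ on $\R X_i$, summed over the $i$-th orbit. Write its eigenvalues as $\beta_iz_1,\ldots,\beta_iz_{R_i}$. Then $\sum z_j\leq R_i$. The form $\beta_i(\Theta_i^{-1}x,x)$ is $G$-invariant and its values on the orbit add up to $N_i$, so they are all equal to $1$. Hadamard's inequality for this form and (\ref{had}) give $\prod z_j\geq\det(X_i)\geq e^{-\Delta}$. Hence $\sum(z_j-1-\log z_j)\leq\Delta$. Since $\max(z-2,0)\leq2(z-1-\log z)$ for $z>0$, any $l$ eigenvalues of $\Theta_i$ have sum at most $2\beta_i(l+\Delta)$. Summing over $i$ gives (\ref{frame}).
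\\
{\bf (B)} Choose generators $b_1,\ldots,b_R$ successively. Among the generators outside $V_{j-1}:=\langle b_1,\ldots,b_{j-1}\rangle_{\R}$ let $b_j$ have the least distance $d_j$ from $V_{j-1}$. Let $u_j\in V_j$ be a unit vector orthogonal to $V_{j-1}$. Call $j$ {\em small} if $d_j^2<9/10$, and {\em large} otherwise. As $\det(X)\leq\prod d_j^2$, there are at most $10\Delta$ small indices.

If $j$ is large, then $b_j$ is the only generator in $V_j\setminus V_{j-1}$. Indeed any other such generator $v$ has $9/10\leq(v,u_j)^2\leq1$. So one of the non-zero vectors $v\pm b_j$ would have norm at most $(1-\sqrt{9/10})^2+4/10<4/5$.

Hence each of the $N-R$ remaining generators $v$ lies in $V_j\setminus V_{j-1}$ for some small $j$. If $i$ is the last large index before $j$, then $\sum_{l=i}^j(v,u_l)^2\geq d_i^2\geq9/10$. If there is no large index before $j$, then $\sum_{l=1}^j(v,u_l)^2=|v|^2\geq4/5$. We apply (\ref{frame}) to those $u_l$ for which $l$ or $l+1$ is small and get
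$$\frac45(N-R)\leq8\beta(20\Delta+\Delta),\qquad\mbox{so}\qquad\Delta\geq\frac{N-R}{210\beta}.$$
Here $\beta=N/R$ if $m=1$ and $\beta\leq2$ if $m>1$. In both cases the lemma follows.
\eb

\subsection{Counting invariant sublattices}

\begin{lemma}\label{count}
Let $\Xi$ be a $G$-lattice with $\min(\Xi)\geq1/2$, $\dim\Xi\leq8g$ and $\dim\Xi^{\Gamma}\leq8p$. Let $s\geq1$ and let $W$ run through the $G$-invariant sublattices of $\Xi$ with $\dim W\leq s$ and $\det(W)\leq p^s$. Then there are at most $p^{Cs}$ possibilities for the space $\eps\Q W$.
\end{lemma}

\bew
After doubling the form we have $\min(\Xi)\geq1$ and $\det(W)\leq(2p)^s$. Let $w_1,\ldots,w_R$ be independent vectors that realise the successive minima of $W$. Minkowski's second theorem gives $\sum\log|w_j|\leq Cs\log p$. Let $\eps\Q W\cong K^r$ and put $R_0:=R-r(p-1)$.

We construct $u_1,\ldots,u_r\in W^{\Gamma}$ with $\eps\Q W=\bigoplus Au_i$. Given $u_1,\ldots,u_{i-1}$, the space $(1-\eps)\Q W\oplus Au_1\oplus\ldots\oplus Au_{i-1}$ has dimension $j-1$, where $j=R_0+(i-1)(p-1)+1$. So it misses some $w\in\{w_1,\ldots,w_j\}$. Since $A=A\hat\Gamma A$, there is $\gamma\in G$ such that it does not contain $Au_i$ for $u_i:=\hat\Gamma\gamma w$. The module $Au_i$ is simple and $|u_i|\leq k|w_j|$. Therefore
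$$(p-1)\sum_{i=1}^r\log|u_i|\leq R\log k+\sum_{j=1}^R\log|w_j|\leq Cs\log p .$$
So the positive integers $b_i:=\lceil\log|u_i|\rceil+2$ have sum at most $B:=Cs(\log p)/p$. There are at most $2^B$ such sequences $(b_i)$. By comparing volumes, $\Xi^{\Gamma}$ contains at most $(3e^{b-2})^{8p}\leq e^{8pb}$ vectors of length $\leq e^{b-2}$. This leaves at most $e^{9pB}$ possibilities for $(u_1,\ldots,u_r)$.
\eb

\section{Short vectors in the genus of $M$.}\label{mean}

Let ${\bf U}$ be the centraliser of $G$ in the orthogonal group of $V$, an algebraic group over $\Q$. It is the unitary group of the totally positive definite Hermitian space ${\mathcal V}=\Hom_G(K,V)$ of dimension $p-1$ over $F$. Let $\Ad$ be the adele ring of $\Q$. We choose $u$ at random with respect to the invariant probability measure on the compact space ${\bf U}(\Q)\backslash{\bf U}(\Ad)$, and write $\E$ for the mean value. The lattice $uM$ is an even $G$-lattice in $V$, and $u$ identifies its discriminant group with $\cD$. In this way every $x\in uM^{\#}$ has a {\em class} in $\cD$.

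In this section we fix a real number $U$ with $1\leq U\leq p^4$ and define $\mu$ and $y$ by
\begin{equation}\label{mu}
U=\left(\frac{2\pi e\mu}{n}\right)^{n/2},\qquad y:=\frac{n}{2\pi\mu}=eU^{-2/n}\in[2,3].
\end{equation}
A vector $x$ is called {\em short} if $0<|x|^2\leq\mu$.

\subsection{The Siegel--Weil formula}

\begin{defn}
A {\em test lattice} is a $G$-lattice $X$ with $X^P=0$, of dimension $0<R\leq4k(p-1)$ and minimum $\geq4/5$, that is generated by vectors of norm $\leq1$.
\end{defn}

For a test lattice $X$ and a $G$-invariant subgroup $B\leq V$ put $B_X:=\Hom_G(X,B)$. For $x\in V_X$ let $g\|x\|^2$ be the square of the Hilbert--Schmidt norm of $x:\R X\to\R V$. Sending $\xi\in X^{\#}$ to $v\mapsto\sum_\gamma(\xi,\gamma^{-1}v)\gamma$ identifies $X^{\#}$ with $\Hom_G(X,\Z G)=\Hom_G(X,\Lambda_0)$. This gives an isometry
\begin{equation}\label{LX}
\Lambda_X\cong(X^{\#})^{\nu},\qquad\mbox{so}\qquad\covol(\Lambda_X)=e^{\nu\Delta(X)/2}.
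\end{equation}
Let ${\mathcal Y}$ be the set of self-adjoint $G$-endomorphisms $Y$ of $\R X$ with $Y(\Q X^{\#})\subseteq\Q X$. Acting diagonally, $Y$ defines a rational quadratic form $q_Y(x)=\frac12(Yx,x)$ on $V_X=(\Q X^{\#})^{\nu}$. The $q_Y(x)$ are exactly the rational linear combinations of the inner products $(x(v),x(v'))$ with $v,v'\in X$.

Let $\psi$ be the character of $\Ad/\Q$ that is $e^{2\pi it}$ on $\R$ and trivial on $\hat\Z$. Let $dx$ give $V_X(\Ad)/V_X$ volume $1$. Then every Schwartz--Bruhat function $\Phi$ on $V_X(\Ad)$ satisfies
\begin{equation}\label{SW}
\E\sum_{x\in V_X\ {\rm injective}}\Phi(u^{-1}x)=\sum_{Y\in{\mathcal Y}}\int_{V_X(\Ad)}\Phi(x)\psi(q_Y(x))\,dx .
\end{equation}
This is the Siegel--Weil formula \cite[Th\'eor\`eme 5]{Weil}, see also \cite[Section 7]{GQT}. Indeed, if $\Q X\cong K^r$, then $V_X\cong{\mathcal V}^r$, the set ${\mathcal Y}$ is the space of Hermitian $r\times r$ matrices over $F$, and Weil's condition $\dim_F{\mathcal V}>2r$ holds because $r\leq4k$ and $\nu>8$. Weil's theorem identifies the mean of the sum over all $x$ with an absolutely convergent Siegel Eisenstein series. Sort the $x$ by their kernels and the terms of the Eisenstein series by the Bruhat decomposition. The two sides become the sums, over all quotient modules of $\Q X$, of the corresponding two sides of (\ref{SW}). So (\ref{SW}) follows by induction on $r$.

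For $Y\in{\mathcal Y}$ and $t\in\R$ we put
$$d(Y):=[YM_X+(M_X)^{\#}:(M_X)^{\#}],\qquad w_t(Y):=d(Y)^{-1/2}\det\Big(1+\frac{(Y-t)^2}{9}\Big)^{-\nu/4}.$$

\begin{cor}\label{basic}
Let ${\mathcal L}\subseteq V_X$ be a union of $a$ cosets of $M_X$, and let $z=y+it$. Then
$$\Big|\,\E\sum_{x\in u{\mathcal L}\ {\rm injective}}e^{-\pi z\|x\|^2}\Big|\leq\frac{a}{\covol(M_X)}\,y^{-R\nu/2}\sum_{Y\in{\mathcal Y}}w_t(Y).$$
\end{cor}

\bew
Let $\Phi$ be the product of the ${\bf U}(\R)$-invariant function $e^{-\pi z\|x\|^2}$ and the characteristic function of the closure of ${\mathcal L}$ over the finite adeles. The real integral in (\ref{SW}) has absolute value $\det(y^2+(Y-t)^2)^{-\nu/4}$, and $y\leq3$. The mean of $\psi\circ q_Y$ over the closure of one coset is a normalised quadratic Gauss sum. Expanding its squared absolute value and using the orthogonality of characters bounds it by $d(Y)^{-1/2}$.
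\eb

\begin{lemma}\label{Ysum}
There is an absolute constant $c_1>0$ such that for all test lattices $X$ and all $|t|\leq1/2$
$$\sum_{0\neq Y\in{\mathcal Y}}w_t(Y)\leq\exp\big(\nu(\Delta(X)/200-c_1p)\big).$$
\end{lemma}

\bew
Let $Y\neq0$ have rank $R_Y$. Then $R_Y\geq p-1$. Put $\den(Y):=[YX^{\#}+X:X]$ and
$$\hgt(Y):=R_Y+\log\den(Y)+\frac12\log\det(1+Y^2).$$
{\bf (A)} {\em At most $p^{Cs}$ elements $Y$ have $\hgt(Y)\leq s$.} \\
By Banaszczyk's transference theorem \cite{Ban} the first successive minimum of $X$ times the last one of $X^{\#}$ is at most $R$. So $\Q X^{\#}$ is spanned by vectors $\xi\in X^{\#}$ of length $\leq2R$. The modules $A\hat\Gamma\gamma\xi$ with $\gamma\in G$ are simple or zero, and their sum is $\Q X^{\#}$. Hence some of the vectors $\hat\Gamma\gamma\xi$ generate a $G$-lattice $B\leq X^{\#}$ with $\R X=\R B\oplus\ker Y$, and $\det(B)\leq(2Rk)^{2R_Y}$. The $G$-lattice
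$$W:=\{(\xi,Y\xi)\mid\xi\in B,\ Y\xi\in X\}\ \leq\ X^{\#}\perp X$$
has dimension $R_Y$ and determinant at most $\den(Y)^2\det(1+Y^2)\det(B)\leq p^{Cs}$. The space $\Q W$ determines the restriction of $Y$ to $B$. So it determines $\im Y$, hence $\ker Y=(\im Y)^{\perp}$, and hence $Y$. By (\ref{had}) we may apply Lemma \ref{count} to $\Xi=X^{\#}\perp X$, which proves (A).
\\
{\bf (B)} {\em We have $d(Y)\geq\den(Y)^{\nu}p^{-2R_Y}$.} \\
The $\Z_F$-module $Q:=(Y\Lambda_X+(\Lambda_X)^{\#})/(\Lambda_X)^{\#}$ has order $\den(Y)^{\nu}$. It is a quotient of $Y\Lambda_X$, which has rank $R_Y$ over $\Z_F$, so $[Q:\varpi^2Q]\leq p^{2R_Y}$. From $\varpi\Lambda_X\subseteq M_X$ and $(M_X)^{\#}\subseteq\varpi^{-1}(\Lambda_X)^{\#}$ we obtain $d(Y)\geq|\varpi^2Q|$.
\\
{\bf (C)} Let $\lambda$ run through the non-zero eigenvalues of $Y$ with multiplicities, and put $X_1:=X\cap\im Y$. The lattice $YX^{\#}=YX_1^{\#}$ has covolume $\prod|\lambda|/\covol(X_1)$, and it has a sublattice of index $\den(Y)$ that is contained in $X_1$. With (\ref{had}) this gives
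$$\log\den(Y)+\sum\log|\lambda|\geq\log\det(X_1)\geq-\Delta(X).$$
There is $0<c\leq1/2$ such that for all real $\lambda\neq0$ and all $|t|\leq1/2$
$$\frac12\log\Big(1+\frac{(\lambda-t)^2}9\Big)-\frac{\log|\lambda|}{100}\ \geq\ c\Big(1+\frac12\log(1+\lambda^2)\Big).$$
Indeed the left hand side is positive. This is clear for $|\lambda|\leq1$, and for $|\lambda|>1$ it follows from $1+\lambda^2/36\geq|\lambda|^{1/18}$. It tends to infinity for $\lambda\to0$ and is asymptotic to $0.99\log|\lambda|$ for $|\lambda|\to\infty$. Combining the last two inequalities with (B) we find
$$w_t(Y)\leq p^{\hgt(Y)}\exp\Big(-\frac{\nu}2\Big(c\hgt(Y)-\frac{\Delta(X)}{100}\Big)\Big).$$
By (A) the sum in the lemma is at most $e^{\nu\Delta(X)/200}\sum_{s\geq p-1}p^{Cs}e^{-c\nu s/2}$. Since $\nu\geq\kappa\log p$, the lemma follows for large $\kappa$.
\eb

\subsection{Regular tuples}

Let $m\leq4$ and let $H_1,\ldots,H_m\leq G$ have orders $h_1,\ldots,h_m$ prime to $p$. Let $\Omega$ be the disjoint union of the $G/H_i$, let $N:=|\Omega|\leq4g$, and let $\Z^{\Omega}$ be the $G$-lattice with orthonormal basis $\Omega$. Since $P$ acts freely on $\Omega$, the lattice $X(\Omega):=\eps\Z^{\Omega}$ is the orthogonal sum of $N/p$ copies of $A_{p-1}^{\#}$. So it is a test lattice with
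\begin{equation}\label{DO}
\Delta(X(\Omega))=\frac Np\log p\leq4k\log p\leq\frac{4p}{\kappa}.
\end{equation}
The elements $x\in V_{X(\Omega)}$ are the tuples $(x_1,\ldots,x_m)$ with $x_i\in V^{H_i}$, and $\|x\|^2=\sum|x_i|^2/h_i$. Proposition \ref{M} (c) shows that
\begin{equation}\label{cov}
\covol(M_{X(\Omega)})=p^{m\tau},\qquad\covol((M^{\#})_{X(\Omega)})=p^{-m\tau}.
\end{equation}

\begin{defn}
A tuple $(x_1,\ldots,x_m)$ of non-zero vectors of $V$ with stabilisers $H_1,\ldots,H_m$ is called {\em regular} if the corresponding map $X(\Omega)\to V$ is injective.
\end{defn}

\begin{prop}\label{regular}
Let $\cA\subseteq\cD^m$ and $0<\alpha\leq1$. Let $Z$ be the number of regular tuples in $uM^{\#}$ with stabilisers $H_1,\ldots,H_m$, with all $|x_i|^2\leq\alpha\mu$, and whose tuple of classes lies in $\cA$.
\begin{itemize}
\item[(a)] $\displaystyle\E Z\leq2|\cA|p^{-m\tau}\prod_{i=1}^m\big(Ue^{-(1-\alpha)n/2}\big)^{1/h_i}$.
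\item[(b)] If $m=1$ and $H_1=1$, then $\E Z\leq C|\cA|p^{-\tau}U/\sqrt n$.
\end{itemize}
\end{prop}

\bew
By Lemma \ref{Ysum} and (\ref{DO}) we have $\sum_{Y\neq0}w_t(Y)\leq e^{-c_1\nu p/2}$ for $X=X(\Omega)$ and $|t|\leq1/2$. Every tuple that is counted satisfies $\pi y\|x\|^2\leq\frac{\alpha n}2\sum1/h_i$, and $R\nu=\sum n/h_i$. So (a) follows from Corollary \ref{basic} with $t=0$, using (\ref{mu}) and (\ref{cov}).

In (b) we have $M_X=M$. The identity operator lies in ${\mathcal Y}$ and $M$ is integral, so $d(Y+1)=d(Y)$. Therefore $f(t):=\sum_Yw_t(Y)$ has period $1$, and
$$\int_{-1/2}^{1/2}f(t)\,dt\leq\int_{-1/2}^{1/2}(1+t^2/9)^{-n/4}dt+e^{-c_1\nu p/2}\leq C/\sqrt n .$$
The characteristic function of $[0,\mu]$ is bounded by
$$s\mapsto\max(\mu+1-s,0)=\frac1{2\pi^2}\int_{\R}e^{\pi z(\mu+1-s)}\frac{dt}{z^2},\qquad z=y+it .$$
So Corollary \ref{basic} gives $\E Z\leq C|\cA|p^{-\tau}e^{\pi y\mu}y^{-n/2}\int_{\R}f(t)(1+t^2)^{-1}dt$. As $e^{\pi y\mu}y^{-n/2}=U$, this proves (b).
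\eb

\subsection{Irregular tuples}

\begin{defn}
A tuple of $m\leq4$ short vectors $x_1,\ldots,x_m$ in distinct orbits of $\pm G$ is called {\em critical} if it is not regular, the lattice $\sum\Z Gx_i$ has minimum at least $\frac45\max|x_i|^2$, and in the case $m>1$ each single vector $x_i$ is regular.
\end{defn}

\begin{prop}\label{critical}
The mean number of critical tuples in $uM^{\#}$ tends to $0$ for $p\to\infty$.
\end{prop}

\bew
There are at most $4g^4$ possibilities for the tuple of stabilisers, and we fix one of them. A critical tuple $x$ defines a map $\Z^{\Omega}\to V$. Let $W$ be its kernel, $X:=\Z^{\Omega}/W$, $R:=\dim X$ and $\sigma:=\min(R,N-R)$. As $x$ is neither zero nor regular, $\sigma\geq p-1$. We call the images of the elements of $\Omega$ in $X$ the generators. They are $N$ distinct non-zero vectors. No two of them are opposite, because $|G|$ is odd and the $x_i$ lie in distinct orbits of $\pm G$. We sort the critical tuples of $V$ by their kernel $W$.
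\\
{\bf (A)} {\em A Euclidean structure on $X$.} \\
Let ${\mathcal C}$ be the set of $G$-invariant positive semidefinite quadratic forms $T$ on $\R X$ such that $T(v)\leq1$ and $T(w)\geq\frac45T(v)$ for all generators $v$ and all $0\neq w\in X$. This set is compact and convex. For every critical $x$ with kernel $W$ it contains the definite form $v\mapsto|x(v)|^2/\mu$. We equip $X$ with a form $T_0\in{\mathcal C}$ of maximal determinant. Then some generator has norm $1$, so $X$ is a test lattice. Lemma \ref{gap} shows that $\Delta:=\Delta(X)$, which depends only on $W$, satisfies
\begin{equation}\label{slack}
\Delta\geq\sigma/420\geq(p-1)/420 .
\end{equation}
Differentiating $\log\det$ at $T_0$ gives $\tr(T_0^{-1}T)\leq R$ for all $T\in{\mathcal C}$. So every critical $x$ with kernel $W$ has $\|x\|^2\leq\mu R/g$, and hence $\pi y\|x\|^2\leq R\nu/2$.
\\
{\bf (B)} {\em For $D:=M^{\#}$ we have $\covol(\Lambda_X)/\covol(D_X)\leq p^{5\sigma}$.} \\
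This quotient does not depend on the Euclidean structure. It is at most $p^R$, because $D_X\subseteq\varpi^{-1}\Lambda_X$ and $\dim_FV_X=R$. To get a second bound we view $V_X$ as a subspace of $V_{X(\Omega)}$. Then $\Lambda_X$ and $D_X$ are the intersections of $\Lambda_{X(\Omega)}$ and $D_{X(\Omega)}$ with $V_X$. Let $\Lambda'$ and $D'$ be the images of the latter two lattices in $V_{X(\Omega)}/V_X$. This space has dimension at most $N-R$ over $F$, and $\varpi\Lambda'\subseteq D'$. By (\ref{LX}), (\ref{DO}) and (\ref{cov})
$$\frac{\covol(\Lambda_X)}{\covol(D_X)}=\frac{\covol(\Lambda_{X(\Omega)})}{\covol(D_{X(\Omega)})}\cdot\frac{\covol(D')}{\covol(\Lambda')}\leq p^{2k\nu+4\tau}\,p^{N-R}\leq p^{5(N-R)} .$$
{\bf (C)} {\em At most $p^{Cs}$ kernels $W$ have $\Delta\leq s$.} \\
Let $\Theta$ be the operator $w\mapsto\sum_v(w,v)v$ on $\R X$, summed over the generators. Its eigenvalues are the squares of the non-zero singular values of $\R^{\Omega}\to\R X$. Since $W$ is a primitive sublattice of the unimodular lattice $\Z^{\Omega}$, we get $\det(X)=\det(\Theta)/\det(W)$. Moreover $\det(\Theta)\leq(N/R)^R\leq\min(N^R,e^{N-R})\leq N^{\sigma}$. So $\det(W)\leq e^{\Delta}N^{\sigma}\leq p^{Cs}$ by (\ref{slack}). The lattice $W^{\perp}\cap\Z^{\Omega}$ has the same determinant as $W$, and one of these two lattices has dimension $\sigma\leq420s$. As $W$ contains all $P$-fixed vectors of $\Z^{\Omega}$, it is determined by $\eps\Q W$ and also by $\eps\Q(W^{\perp}\cap\Z^{\Omega})$. Now (C) follows from Lemma \ref{count} for $\Xi=\Z^{\Omega}$.
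\\
{\bf (D)} We apply Corollary \ref{basic} to ${\mathcal L}=D_X$ and $t=0$. By (A), (B), (\ref{LX}) and Lemma \ref{Ysum} the mean number of critical tuples in $uM^{\#}$ with kernel $W$ is at most
$$(e/y)^{R\nu/2}\,p^{5\sigma}e^{-\nu\Delta/2}\big(1+e^{\nu\Delta/200}\big)\leq p^{C\Delta}e^{-\nu\Delta/4}.$$
Here we used (\ref{slack}) and $(e/y)^{R\nu/2}\leq U^4\leq p^{16}$. By (C) the total is at most
$$4g^4\sum_{s\geq(p-1)/420}p^{Cs}e^{-\nu(s-1)/4},$$
which tends to $0$ if $\kappa$ is large.
\eb

\begin{cor}\label{allregular}
With probability tending to $1$, every tuple of at most four short vectors of $uM^{\#}$ in distinct orbits of $\pm G$ is regular, and $uM$ contains no short vector.
\end{cor}

\bew
We use Proposition \ref{regular} (a) with $m=1$ and note that $n/h_1\geq\nu(p-1)$. The mean number of regular vectors of norm $\leq\frac45\mu$ in $uM^{\#}$ is at most $2gp^{\tau}Ue^{-\nu(p-1)/10}$. The mean number of regular short vectors in $uM$ is at most $2gp^{-\tau}U$. Both tend to $0$. So we may assume that there are no such vectors and, by Proposition \ref{critical}, no critical tuples.

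A short minimal vector of $uM^{\#}$ is either regular or critical. Hence $\min(uM^{\#})>\frac45\mu$, and the condition on the minimum in the definition of a critical tuple holds for all tuples of short vectors. It follows first that all short vectors are regular, and then that all tuples in question are regular.
\eb

\section{Choosing the overlattice.}\label{overlattice}

This section only deals with the hyperbolic space $\cD$ of dimension $2\tau$ over $\F_p$. Write $b$ for its bilinear form. There are $\prod_{i=0}^{\tau-1}(p^i+1)$ maximal totally isotropic subspaces. So a random one contains a given totally isotropic subspace of dimension $j$ with probability
$$\pi_j=\prod_{i=1}^j(p^{\tau-i}+1)^{-1}.$$
In particular any $p^{\tau-1}$ non-zero isotropic vectors can be avoided. We gain a factor of order $\tau$ for sets with few additive relations.

\begin{prop}\label{sieve}
Let $p$ be large and let $\cS\subseteq\cD$ be a set of pairwise non-proportional non-zero isotropic vectors. Assume that $|\cS|\leq\tau p^{\tau-1}/1000$ and that the equation $a_1+a_2=a_3+a_4$ has at most $p^{2\tau+30}$ solutions in $\cS^4$. Then some maximal totally isotropic subspace $\cW\leq\cD$ is disjoint from $\cS$.
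\end{prop}

\bew
Put $S:=|\cS|$ and $\lambda:=Sp^{1-\tau}$. We may assume that $1\leq\lambda\leq\tau/1000$. Let $J$ be the largest odd integer $\leq\tau/50$ and choose $\cW$ uniformly at random.
\\
{\bf (A)} For $\xi\in\cD$ let $\phi(\xi):=S^{-1}\sum_{a\in\cS}e^{2\pi ib(\xi,a)/p}$. By the orthogonality of characters $\sum_\xi|\phi(\xi)|^4\leq p^{4\tau+30}S^{-4}\leq p^{34}$. So the set
$$B:=\{\xi\in\cD\mid|\phi(\xi)|>p^{-\tau/10}\}$$
has at most $p^{\tau/2}$ elements, and $0\in B$. Call a subset of $\cS$ {\em good} if its elements are pairwise orthogonal and no non-trivial linear combination of them lies in $B$. Good sets are linearly independent, and subsets of good sets are good. Let $g_j$ be the number of good sets of size $j$.

Let $I$ be good of size $j<J$. The number of $a\in\cS$ orthogonal to $I$ is
$$Sp^{-j}\sum_{\xi\in\langle I\rangle}\phi(\xi)=Sp^{-j}\big(1+O(p^{j-\tau/10})\big).$$
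For all but at most $p^{j+1}|B|$ of them $I\cup\{a\}$ is a good set of size $j+1$. Therefore
\begin{equation}\label{rec}
(j+1)g_{j+1}=g_jSp^{-j}\big(1+O(p^{-\tau/15})\big).
\end{equation}
So for $j\leq J$ the mean number of good sets of size $j$ in $\cW$ is
$$e_j:=g_j\pi_j=\frac{\lambda^j}{j!}\big(1+O(p^{-\tau/20})\big).$$
{\bf (B)} Call a subset of $\cS$ {\em exceptional} if it is not good but has the form $I\cup\{a\}$ with $I$ good. We claim that for $1\leq j\leq J$ the mean number of exceptional sets of size $j$ in $\cW$ is at most $e_{j-1}p^{-\tau/3}$.

Those with $a\notin\langle I\rangle$ contribute at most $g_{j-1}p^j|B|\pi_j\leq e_{j-1}p^{2j-\tau/2}$.

If $a\in\langle I\rangle$, then $j\geq3$, because the elements of $\cS$ are pairwise non-proportional. Moreover $a=c'a'+c''a''+\xi$ with distinct $a',a''\in I$, with $c',c''\in\F_p^*$ and with $\xi\in\langle I'\rangle$, where $I':=I\setminus\{a',a''\}$. There are at most $g_{j-3}p^{j-1}$ choices for $(I',\xi,c',c'')$. Fix one and let $r(v)$ be the number of $(a',a'')\in\cS^2$ with $c'a'+c''a''=v$. Then $\sum_vr(v)^2$ counts the solutions of $c'(a_1-a_3)=c''(a_4-a_2)$ in $\cS^4$. By the Cauchy--Schwarz inequality their number is at most the number for $c'=c''=1$, so it is at most $p^{32}S^2$. Hence $\sum_{a\in\cS}r(a-\xi)\leq p^{16}S^{3/2}$. By (\ref{rec}) we have $g_{j-3}\leq2j^2p^{2j}S^{-2}g_{j-1}$. Each of these sets lies in $\cW$ with probability $\pi_{j-1}$, so they contribute at most $2j^2p^{3j+16}S^{-1/2}e_{j-1}$. Since $j\leq\tau/50$ and $S\geq p^{\tau-1}$, the claim follows.
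\\
{\bf (C)} Among the subsets of $\cS\cap\cW$ of size $\leq J$, let $Z$ be the number of good sets of even size, minus the number of good sets of odd size, minus the number of exceptional sets. Assume that there is some $a\in\cS\cap\cW$. Taking the symmetric difference with $\{a\}$ maps the good sets of even size $\leq J-1$ injectively to good or exceptional sets of odd size $\leq J$. So $Z\leq0$ in this case. On the other hand (A) and (B) show that the mean of $Z$ is
$$\sum_{j=0}^J\frac{(-\lambda)^j}{j!}+O(e^{\lambda}p^{-\tau/20})\ \geq\ e^{-\lambda}-\frac{\lambda^{J+1}}{(J+1)!}-Ce^{\lambda}p^{-\tau/20}.$$
Here $e^{-\lambda}\geq e^{-\tau/1000}$ and $\lambda^{J+1}/(J+1)!\leq(e\lambda/(J+1))^{J+1}\leq e^{-\tau/100}$. So the mean is positive and some $\cW$ is disjoint from $\cS$.
\eb

\section{Proof of Theorem \ref{main}.}

We put
$$U:=\delta g\tau\sqrt n$$
with a small absolute constant $\delta>0$. Then $1\leq U\leq p^4$ for large $p$, and $\mu$ is defined by (\ref{mu}).
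\\
{\bf (A)} Let $Z_1$ be the number of $G$-orbits of regular short vectors in $uM^{\#}$ with isotropic class. There are at most $2p^{2\tau-1}$ isotropic classes. By Proposition \ref{regular} (b) the orbits of length $g$ contribute at most $C\delta\tau p^{\tau-1}$ to $\E Z_1$.

For any other orbit there is a subgroup $H\leq\Gamma$ of order $h\geq3$ such that the orbit contains $k/h$ vectors with stabiliser $H$. The convex function $hp^{4/h}$ is at most $3p^{4/3}$ on $[3,k]$, and $k$ has at most $2\sqrt k$ divisors. By Proposition \ref{regular} (a) these orbits contribute at most
$$4p^{\tau-1}\sum_{h\mid k,\ h\geq3}\frac hk\,U^{1/h}\leq24\,p^{\tau-1}\frac{p^{4/3}}{\sqrt k}=o(\tau p^{\tau-1}).$$
For small $\delta$ Markov's inequality now gives $Z_1\leq\tau p^{\tau-1}/1000$ with probability at least $1/2$.
\\
{\bf (B)} Let $Z_4$ be the number of regular quadruples of short vectors in $uM^{\#}$ whose classes satisfy $a_1+a_2=a_3+a_4$. Let $Z_3$ be the number of regular triples of short vectors whose classes satisfy $2a_1=a_2+a_3$. Summing Proposition \ref{regular} (a) over the stabilisers we get
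$$\E(Z_4+2Z_3)\leq2g^4U^4p^{2\tau}+4g^3U^3p^{\tau}\leq p^{2\tau+25}.$$
So $Z_4+2Z_3\leq p^{2\tau+29}$ with probability tending to $1$.
\\
{\bf (C)} Fix $u$ such that the bounds in (A) and (B) and the conclusion of Corollary \ref{allregular} hold. Then no short vector of $uM^{\#}$ has class $0$. For each isotropic line of $\cD$ that contains the class of a short vector, choose one such vector. Let $\cS$ be the set of classes of the chosen vectors. Since $G$ acts trivially on $\cD$, these vectors lie in distinct orbits of $\pm G$. So any four or fewer of them form a regular tuple. Hence $|\cS|\leq Z_1$, and the equation $a_1+a_2=a_3+a_4$ has at most
$$2|\cS|^2+2Z_3+Z_4\leq p^{2\tau+30}$$
solutions in $\cS^4$. By Proposition \ref{sieve} there is a maximal totally isotropic subspace $\cW$ disjoint from $\cS$. Its preimage $L$ in $uM^{\#}$ is an even unimodular lattice with $G\leq\Aut(L)$ and without short vectors, so $\min(L)>\mu$.
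\\
{\bf (D)} By Stirling's formula the packing density of $L$ is at least
$$2^{-n}\frac{(\pi\mu)^{n/2}}{(n/2)!}=(1+o(1))\frac{U}{\sqrt{\pi n}}\,2^{-n}=(1+o(1))\frac{\delta g\tau}{\sqrt\pi}\,2^{-n}.$$
Here $g\tau\geq n^{3/2}/(2\nu)$ and $\nu\leq2\kappa\log p$, which gives the bound on the density. The bound on the minimum follows from $2\pi e\mu=nU^{2/n}\geq n+2\log U$.

Finally let $x$ be large and let $\nu$ be the least multiple of $4$ with $\nu\geq\kappa\log(2x)$. By the Siegel--Walfisz theorem there is a prime $p\equiv\nu+1\pmod{2\nu}$ in $[x,2x]$. This prime satisfies (\ref{param}).
\eb

\begin{rem}
In the notation of \cite{Nebe} the elements of order $p$ in $G$ act on $L$ with type $p-(p-1,0)-0$, and the elements of prime order $\ell\mid k$ with type $\ell-(n/\ell,n/\ell)-n/\ell$. These are the analogues of the types $13-(4,0)-0$ and $3-(16,16)-16$, which both occur for the extremal lattice $P_{48n}$.
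\end{rem}

\end{document}
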